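\documentclass[11pt,reqno]{amsproc}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}

\title{Laminar structure and regularity in planar incompressible elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of the Dirichlet energy among area-preserving maps of the plane, the model problem of incompressible elasticity. We show that a Lipschitz minimizer is real-analytic wherever it is locally injective. Hence it is analytic outside a discrete set, and everywhere if it is one-to-one. Previously only partial regularity was known, under an additional nondegeneracy assumption. The proof regards the deformation as a pair of laminar stream functions and relaxes their streamlines by curve shortening. We also show that entire injective Lipschitz minimizers are affine, as are all classical equilibria with periodic gradient.
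\end{abstract}

\maketitle

\section{Introduction}

An incompressible neo-Hookean body in plane strain is described by a deformation $f:\Omega\to\R^2$ of an open set $\Omega\subset\R^2$, with stored energy
\[
E[f;\Omega]=\int_\Omega |Df|^2\rmd z .
\]
Its equilibria satisfy, for some pressure $p$,
\begin{equation}\label{equil}
\Delta f=(\operatorname{cof}Df)\nabla p,\qquad \det Df=1 .
\end{equation}
We call $f\in W^{1,2}_{\rm loc}(\Omega;\R^2)$ a \emph{minimizer} if $\det Df=1$ a.e.\ and $E[f;B]\leq E[\tilde f;B]$ whenever $B\Subset\Omega$ is a disc, $\tilde f\in W^{1,2}(B;\R^2)$, $\det D\tilde f=1$ a.e., and $\tilde f-f$ has compact support in $B$. Minimizers with prescribed boundary values exist by the work of Ball \cite{Ball77}. Their regularity is a long-standing problem \cite{Ball02}, and singularities have not been excluded even for minimizers that are Lipschitz homeomorphisms. Our main result excludes them.

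\begin{theorem}\label{thm:main}
Let $f$ be a locally Lipschitz minimizer in $\Omega$. Then $f$ is real-analytic near every point at which it is locally injective. In particular, $f$ is analytic outside a discrete subset of $\Omega$, and in all of $\Omega$ if it is one-to-one.
\end{theorem}

The closest earlier result is due to Evans and Gariepy \cite{EG}. They proved that a Lipschitz minimizer is $C^{1,\alpha}$ on a dense open set, provided it is nondegenerate: locally $e'\cdot Df\,e\geq\mu>0$ for some fixed unit vectors $e,e'$. Nondegeneracy implies local injectivity, so Theorem \ref{thm:main} shows that their singular set is empty. It also dispenses with nondegeneracy. Bauman, Owen and Phillips \cite{BOP} proved smoothness of solutions that are already in $W^{2,r}$ for some $r>2$. For the pressure and further conditional results see \cite{CK,Kar}. To our knowledge, everywhere regularity was not known for Lipschitz minimizers without a smallness assumption or additional differentiability. We do not prove that minimizers are Lipschitz, and that question remains open.

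Our starting point is a theorem in hydrodynamics. Let $g=(g_1,g_2)$ be a local inverse of $f$, and write $\{u,v\}=\nabla^\perp u\cdot\nabla v$. The maps $f$ and $g$ have the same Dirichlet energy, and \eqref{equil} becomes
\begin{equation}\label{pair}
\{g_1,\Delta g_1\}+\{g_2,\Delta g_2\}=0,\qquad \{g_1,g_2\}=1 .
\end{equation}
With one function in place of two, the first equation is the steady Euler equation. Drivas and Nualart \cite{DN} proved that a $C^2$ steady Euler flow in the periodic channel or the annulus is parallel or circular as soon as it is \emph{laminar}, meaning that all its streamlines are non-contractible loops. Their explanation is that streamlines behave like elastic bands: the Dirichlet energy can be lowered by shortening them at fixed enclosed area, and only islands can obstruct this. In \eqref{pair} there are no islands, since the constraint forbids critical points of $g_1$ and $g_2$. One may therefore expect rigidity, and rigidity at small scales is regularity.

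The sliding and symmetrization methods of \cite{DN} act on one function at a time. We need a motion that shortens the bands of $g_1$, preserves area, and also lowers the energy of $g_2$. Curve shortening does all three. Let $\theta$ be the angle of $\nabla g_1$ and $T$ the unit tangent to the level lines of $g_1$. The divergence-free field $\nabla^\perp\theta$ moves these lines by their curvature, and for both $u=g_1$ and $u=g_2$,
\begin{equation}\label{formal}
\nabla^\perp\theta\cdot\nabla u=-D^2u(T,T),\qquad \Delta u\; D^2u(T,T)=|D^2u\,T|^2+\det D^2u .
\end{equation}
The determinant is a divergence. Up to boundary terms, the energy thus decreases at the rate $2\sum_i\int|D^2g_i\,T|^2$. Since a minimizer has no energy to lose, this rate should be bounded by the boundary terms.

This computation presupposes the second derivatives that it is meant to produce. It cannot be justified by mollifying $f$, which destroys the constraint, and the motion must also be cut off without changing areas. We therefore run the flow for a positive time, starting from smooth approximations that do not preserve area. Along this flow the error in the Jacobian contracts, while the distortion energy $\int|Df|^2/\det Df$ still dissipates. The cutoff is imposed across a laminar family of closed material loops, and it is compensated exactly by sliding the particles along each loop.

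Several ingredients have precedents. The angle of the velocity is central in the work of Hamel and Nadirashvili \cite{HN}. Alazard and Said \cite{AS} found that pairing vorticity with a Lagrangian rotation angle yields a sum of squares for the time-dependent Euler equations, and \eqref{formal} is an elastic analogue of their identity. Wang \cite{Wang} deformed smooth area-preserving maps by mean curvature flow. Our parametrization of curve shortening is that of Deckelnick and Dziuk \cite{DD}, and the distortion energy is studied in \cite{AIMO}. Estimating a minimizer by its dissipation along an auxiliary flow is the flow interchange principle of \cite{MMS}.

Our estimates are invariant under scaling, and so they give a Liouville theorem.

\begin{cor}\label{cor:liouville}
Every injective Lipschitz minimizer $f:\R^2\to\R^2$ is affine.
\end{cor}

For classical solutions minimality is not needed, and we obtain the elastic counterpart of the theorem of \cite{DN}. It complements the uniqueness theorem of Knops and Stuart \cite{KS} for affine data on the boundary of a star-shaped domain.

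\begin{theorem}\label{thm:periodic}
Let $f\in C^2(\R^2;\R^2)$ and $p\in C^1(\R^2)$ solve \eqref{equil}. If $Df$ is periodic with respect to a lattice, then $f$ is affine.
\end{theorem}

Section \ref{sec:loops} establishes estimates for material loops under curve shortening that depend only on a bi-Lipschitz constant. Section \ref{sec:relax} assembles these loops into a deformation and computes its energy. In Section \ref{sec:second} we use this deformation as a competitor and obtain square integrable second derivatives. Sections \ref{sec:reg} and \ref{sec:periodic} prove the results stated above.

\section{Key properties of material loops under curve shortening}\label{sec:loops}

We identify $\R^2$ with $\mathbb{C}$ and write $v^\perp=iv$ and $v\times w=v^\perp\cdot w$. In this section and the next, $f:B_4\to\R^2$ is a \emph{smooth} orientation-preserving $L$-bi-Lipschitz embedding. It is not assumed to preserve area or to minimize anything. The constants $C$, $\tau_0$, $t_0$ are positive and depend only on $L$, and $u\sim1$ means $C^{-1}\leq u\leq C$.

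\subsection{A laminar family of loops}
On the annulus $\A=\{1\leq|z|\leq3\}$ we use the coordinates
\[
z=\sqrt{2c}\,e^{ia},\qquad a\in\R/2\pi\mathbb{Z},\quad c\in I=[\tfrac12,\tfrac92],\qquad \rmd z=\rmd a\rmd c .
\]
Let $\Gamma_{c,\tau}$ be the curve shortening flow of the loop $a\mapsto f(\sqrt{2c}\,e^{ia})$, with parametrization $X(\cdot,c,\tau)$ satisfying $X_\tau=X_{ss}=-\kappa\nu$. Here $s$ is arclength, $T=X_s$, $\nu=e^{i\theta}$ is the outer normal, and $\kappa=\theta_s$.

By the theorems of Gage--Hamilton and Grayson \cite{GH,Gr}, the loops remain smooth and embedded until the enclosed area, which decreases at the rate $2\pi$, vanishes. Thus $X$ is smooth in all variables for $c\in I$ and $0\leq\tau\leq\tau_0$, and the lengths are bounded below by $C^{-1}$. We will decrease $\tau_0$ finitely many times.

Huisken \cite{Hu98} proved that the minimum of $|y-y'|\big/\big(\frac{\Lambda}{\pi}\sin\frac{\pi\ell}{\Lambda}\big)$ is nondecreasing along the flow, where $\Lambda$ is the length of the loop and $\ell=\ell(y,y')$ is the distance along it. Hence
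\begin{equation}\label{chordarc}
\ell(y,y')\leq C|y-y'|\qquad\text{for }y,y'\in\Gamma_{c,\tau}.
\end{equation}

Put $\Box=\partial_\tau-\partial_s^2$. We recall that $\partial_\tau\rmd s=-\kappa^2\rmd s$ and $\Box\theta=0$. The linearized equation
\begin{equation}\label{jacobi}
\Box v=\kappa^2v
\end{equation}
is satisfied by the \emph{spacing} $h=X_c\cdot\nu$, and by $u_s$ whenever $\Box u=0$. It preserves signs, and $\int|v|\rmd s$ is nonincreasing for each of its solutions.

\begin{lemma}\label{lem:curv}
For $0<\tau\leq\tau_0$ we have $|\kappa|\leq C\tau^{-1/2}$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of flows, all with the same $L$, for which the maximum of $\tau\kappa^2$ on $[0,\tau_0]$ tends to infinity. Translate a point of maximum to the origin of space-time, and rescale parabolically so that $|\kappa|=1$ there. The rescaled flows satisfy $\kappa^2\leq2$ on intervals $[-R_k,0]$ with $R_k\to\infty$, and their lengths tend to infinity. By interior estimates and \eqref{chordarc}, a subsequence converges smoothly to a flow $(\Gamma_\tau)_{\tau\leq0}$ of complete, connected, noncompact curves. These satisfy \eqref{chordarc}, and $|\kappa|=1$ at $0\in\Gamma_0$.

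Let $\widetilde\Gamma_\tau=|\tau|^{-1/2}\Gamma_\tau$ and $G(\tau)=(4\pi)^{-1/2}\int_{\widetilde\Gamma_\tau}e^{-|y|^2/4}\rmd s$. The function $G$ is bounded by \eqref{chordarc}, and it tends to $1$ as $\tau\uparrow0$. The monotonicity formula \cite{Hu90} reads
\[
|\tau|\,G'(\tau)=-(4\pi)^{-1/2}\int_{\widetilde\Gamma_\tau}\big(\kappa-\tfrac12\,y\cdot\nu\big)^2e^{-|y|^2/4}\rmd s .
\]
So $G\geq1$, and the right side tends to zero along some sequence $\tau_k\to-\infty$.

Since $G\geq1$, the curves $\widetilde\Gamma_{\tau_k}$ meet a fixed disc. Parametrized by arclength from a point of that disc, they have curvature bounded in $L^2_{\rm loc}$. A subsequence converges in $C^1_{\rm loc}$ to an unbounded curve on which $\kappa=\frac12y\cdot\nu$. Differentiation shows that $\kappa e^{-|y|^2/4}$ is constant on such a curve. As $|\kappa|\leq|y|/2$, the constant is zero, and the curve is a line through the origin.

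By \eqref{chordarc} and dominated convergence, $G(\tau_k)\to1$ along the subsequence. Hence $G\equiv1$, and every $\widetilde\Gamma_\tau$ satisfies $\kappa=\frac12y\cdot\nu$. Every $\Gamma_\tau$ is then a line, contradicting $|\kappa|=1$ at the origin.
\end{proof}

\subsection{Labels, spacing and angle}
Let $\alpha$ be the circle-valued solution of $\Box\alpha=0$ with $\alpha=a$ at $\tau=0$, and let $\rho=\alpha_s$. At $\tau=0$ we have $\rho=1/|X_a|$ and $h=\rho\det Df$. Both $\rho$ and $h$ solve \eqref{jacobi}. It follows that $\rho\geq C^{-1}$ and $L^{-2}\rho\leq h\leq L^2\rho$ at all times, and that
\begin{equation}\label{contract}
\int_{\Gamma_{c,\tau}}|h-\rho|\rmd s\leq\int_0^{2\pi}\big|\det Df(\sqrt{2c}\,e^{ia})-1\big|\rmd a .
\end{equation}
In particular $\alpha$ is a parameter on each loop. We denote by $\gamma(a,c,\tau)$ the point of $\Gamma_{c,\tau}$ at which $\alpha=a$.

\begin{lemma}\label{lem:labels}
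For $0\leq\tau\leq\tau_0$ we have $\rho\sim1$, $h\sim1$ and $|\gamma(a,c,\tau)-\gamma(a,c,0)|\leq C\sqrt\tau$.
\end{lemma}

\begin{proof}
Comparison with shrinking circles shows that $\Gamma_{c,\tau}$ lies within distance $\sqrt{2\tau}$ of $\Gamma_{c,0}$. The circle-valued function $A=\arg f^{-1}$ is locally $C$-Lipschitz in a $C^{-1}$-neighborhood of $f(\A)$. Fix $\tau_1\in(0,\tau_0]$ and mollify $A$ at the scale $\delta=\sqrt{\tau_1}$. For $\tau_0$ small, the resulting function satisfies, along the flow,
\[
|A_\delta-A|\leq C\delta,\qquad |\nabla A_\delta|\leq C,\qquad |\Box(A_\delta\circ X)|=|D^2A_\delta(T,T)|\leq C/\delta .
\]
The difference $u=\alpha-A_\delta\circ X$ lifts to a real-valued function that is $O(\delta)$ at $\tau=0$. The maximum principle gives $|u|\leq C\delta$ on $[0,\tau_1]$. Thus the modulus and the argument of $f^{-1}(\gamma(a,c,\tau_1))$ are within $C\delta$ of $\sqrt{2c}$ and $a$. This proves the last assertion.

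On $[\tau_1/2,\tau_1]$, Lemma \ref{lem:curv} and the bound $|u_s-\rho|\leq C$ give
\[
\Box\big((\tau-\tfrac{\tau_1}2)\rho^2\big)\leq C\rho^2,\qquad \Box(u^2)\leq-\rho^2+C .
\]
For a large constant $K$ we therefore have $\Box\big((\tau-\frac{\tau_1}{2})\rho^2+Ku^2\big)\leq C$. The expression in parentheses is at most $C\tau_1$ at time $\tau_1/2$, hence also at time $\tau_1$. So $\rho\leq C$, and the bounds on $h$ follow.
\end{proof}

The loops have turning number one, so $\theta-\alpha$ has a smooth real-valued branch $w$ on the whole family. It satisfies $\Box w=0$. The loops may spiral at small scales, and $w$ need not be bounded in terms of $L$. It is enough to control it at one point of each loop.

\begin{lemma}\label{lem:angle}
The branch $w$ can be chosen so that $\min_{\Gamma_{c,\tau}}|w|\leq C$ for all $c\in I$ and $\tau\in[0,\tau_0]$.
\end{lemma}

\begin{proof}
For $a\leq a'\leq a+\pi$ the quotient
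\[
Q(a,a',c,\tau)=\frac{\gamma(a',c,\tau)-\gamma(a,c,\tau)}{e^{ia'}-e^{ia}}
\]
is continuous and does not vanish. Let $\Theta$ be a continuous branch of its argument. On the diagonal $a'=a$, it is a branch $w$ of $\theta-\alpha$.

The function $Q(a,a+\pi,c,0)$ is $C$-Lipschitz in $(a,c)$, with modulus at least $1/L$. By Lemma \ref{lem:labels}, it changes by less than $1/(2L)$ up to time $\tau_0$. We can thus choose the branch so that $|\Theta(a,a+\pi,c,\tau)|\leq C$ for $a\in[0,2\pi]$.

Now let $a_0\in[0,2\pi]$ label a lowest point of $\Gamma_{c,\tau}$. The chords issuing from this point lie in a half-plane. Hence $|\Theta(a_0,a_0,c,\tau)-\Theta(a_0,a_0+\pi,c,\tau)|\leq2\pi$, which gives $|w|\leq C$ at that point.
\end{proof}

\section{Relaxation of the loops at fixed area}\label{sec:relax}

\subsection{Construction of the deformation}
Fix $\chi=\chi_0^4$, where $\chi_0\in C_c^\infty((\frac12,\frac92);[0,1])$ equals $1$ on $[1,4]$. Then
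\begin{equation}\label{cutoff}
|\chi'|\leq C\chi^{3/4},\qquad|\chi''|\leq C\chi^{1/2}.
\end{equation}
For $0\leq t\leq t_0\leq 1$, we let the loop with index $c$ shorten for the time $t\chi(c)$. It loses the area $2\pi t\chi(c)$, so we put
\[
m=2(c-t\chi),\qquad \lambda=\tfrac12m_c=1-t\chi' .
\]
On $\Gamma_{c,t\chi(c)}$ we slide the labels, replacing $\alpha$ by
\[
\tilde\alpha=\alpha-\frac{t\chi'}{\lambda}\,w,\qquad\text{so that}\qquad \tilde\alpha_s=\frac{\rho-t\chi'\kappa}{\lambda}.
\]
By Lemma \ref{lem:curv} and \eqref{cutoff}, $|t\chi'\kappa|\leq C\sqrt t$. For $t_0$ small we thus have $\lambda\sim1$, $m\sim 1$ and $\tilde\alpha_s\sim1$. Let $\f(a,c,t)$ be the point of $\Gamma_{c,t\chi(c)}$ at which $\tilde\alpha=a$. This is a smooth function of all its variables. Define $f^t:B_4\to\R^2$ by
\[
f^t(\sqrt m\,e^{ia})=\f(a,c,t)\quad\text{on }\A,\qquad f^t=f\quad\text{elsewhere}.
\]
Then $f^0=f$, and $f^t=f$ near $\partial\A$.

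From now on all quantities are regarded as functions of $(a,c,t)$. We write $\oint$ for $\int_0^{2\pi}\cdot\rmd a$, and $\|\cdot\|$ for the corresponding $L^2$ norm on a single loop. Set
\[
\eta=\f_a,\quad \xi=\f_c,\quad q=|\eta|,\quad J=\xi\times\eta,\quad \vartheta=w/\lambda,\quad \beta=\chi'\vartheta/\lambda .
\]
Note that $\vartheta$ is a branch of $\theta-a$, and that $\det Df^t=J/\lambda$.

\begin{lemma}\label{lem:flow}
For $0<t\leq t_0$ we have $q\sim1$, $J\sim1$, and
\begin{equation}\label{Jdefect}
\oint|J-\lambda|\leq\oint|\det Df-1| .
\end{equation}
Moreover,
\begin{equation}\label{flow}
\f_t=\chi\,\frac{\eta_a}{q^2}+\beta\eta ,
\end{equation}
and
\begin{equation}\label{beta}
|\beta_a|\leq C|\chi'|(1+|\theta_a|)\leq Ct^{-1/2},\qquad \|\beta\|+\|\beta_c\|\leq C\chi^{1/2}\big(1+\|\theta_a\|+\|\theta_c\|\big).
\end{equation}
In the estimate for $\|\beta\|$ alone, the term $\|\theta_c\|$ can be omitted.
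\end{lemma}

\begin{proof}
We have $q=1/\tilde\alpha_s$ and $\xi\cdot\nu=h-t\chi'\kappa$. Hence
\[
J=q\,(h-t\chi'\kappa),\qquad J-\lambda=q\,(h-\rho).
\]
Since $q\rmd a=\rmd s$, the first claims follow from Lemma \ref{lem:labels} and \eqref{contract}.

Next, $\tilde\alpha=\theta-w/\lambda$, where $\Box\theta=\Box w=0$ and $\lambda_t=-\chi'$. Following the normal motion of the loop, $\tilde\alpha$ therefore changes at the rate $\chi\tilde\alpha_{ss}-\beta$. This gives $\f_t=\chi X_{ss}-(\chi\tilde\alpha_{ss}-\beta)\eta$. As $X_{ss}=\eta_a/q^2+\tilde\alpha_{ss}\eta$, we obtain \eqref{flow}.

Finally,
\[
\beta_a=\frac{\chi'}{\lambda}(\theta_a-1),\qquad \beta_c=\frac{\chi''}{\lambda^2}\,\vartheta+\frac{\chi'}{\lambda}\,\theta_c .
\]
We have $\theta_a=q\kappa$, and $\sup_a|\vartheta|\leq C(1+\|\theta_a\|)$ by Lemma \ref{lem:angle}. Together with Lemma \ref{lem:curv} and \eqref{cutoff}, this proves \eqref{beta}.
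\end{proof}

\subsection{Evolution of the gradient}

\begin{lemma}\label{lem:evol}
Let $N=(\eta_a\times\xi_a)/q^4$. Then
\begin{align}
\eta_t&=\chi(\eta_a/q^2)_a+(\beta\eta)_a,\label{eta}\\
\xi_t&=\chi(\xi_a/q^2)_a+(\beta\xi)_a+2\chi N\eta^\perp+\chi'\eta_a/q^2+\beta_c\eta-\beta_a\xi,\label{xi}\\
J_t&=\chi(J_a/q^2)_a+(\beta J)_a-\chi'\theta_a,\label{J}\\
\oint N&=\frac12\,\partial_c\oint\frac{\theta_a}{q^2}.\label{null}
\end{align}
\end{lemma}

\begin{proof}
Differentiating \eqref{flow} in $a$ gives \eqref{eta}. For \eqref{xi}, differentiate in $c$ and use $\eta_c=\xi_a$ together with
\[
(\eta_a/q^2)_c-(\xi_a/q^2)_a=\frac{2}{q^4}\big((\eta\cdot\eta_a)\xi_a-(\eta\cdot\xi_a)\eta_a\big)=2N\eta^\perp .
\]
In $J_t=\xi_t\times\eta+\xi\times\eta_t$, the two diffusion terms contribute $\chi(J_a/q^2)_a+2\chi q^2N$. The term $2\chi N\eta^\perp\times\eta=-2\chi q^2N$ cancels the second summand. Also $\eta_a\times\eta=-q^2\theta_a$, and the terms containing $\beta$ add up to $(\beta J)_a$. This proves \eqref{J}.

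Since $\eta=iqe^{i\theta}$, we have
\[
N=q^{-3}(q_a\theta_c-q_c\theta_a)=\tfrac12(\theta_a/q^2)_c-\tfrac12(\theta_c/q^2)_a ,
\]
and \eqref{null} follows.
\end{proof}

We first derive a crude bound on each loop separately.

\begin{lemma}\label{lem:crude}
For $c\in I$ and $0\leq t\leq t_0$ we have $\|\xi\|\leq C$ and $\|\f(\cdot,c,t)-\f(\cdot,c,0)\|\leq C\sqrt t$.
\end{lemma}

\begin{proof}
By \eqref{eta} and \eqref{beta},
\[
\partial_t\|\eta\|^2=-2\chi\|\eta_a/q\|^2+\oint\beta_aq^2\leq-C^{-1}\chi\|\eta_a\|^2+Ct^{-1/2}.
\]
Hence $\int_0^{t_0}\chi\|\eta_a\|^2\rmd t\leq C$. Since $|\theta_a|\leq C|\eta_a|$, equation \eqref{flow} gives $\|\f_t\|\leq C(1+\chi^{1/2}\|\eta_a\|)$. The second assertion follows.

From \eqref{xi} and $\xi\cdot\eta^\perp=-J$ we obtain
\[
\partial_t\|\xi\|^2=-2\chi\|\xi_a/q\|^2+\oint\Big(-4\chi JN+2\chi'\frac{\xi\cdot\eta_a}{q^2}-\beta_a|\xi|^2+2\beta_c\,\xi\cdot\eta\Big).
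\]
Here $|N|\leq C|\eta_a||\xi_a|$ and $|\theta_c|\leq C|\xi_a|$. By \eqref{cutoff}, \eqref{beta} and Young's inequality,
\[
\partial_t\|\xi\|^2\leq C\chi\|\eta_a\|^2+Ct^{-1/2}(1+\|\xi\|^2).
\]
Gronwall's lemma completes the proof.
\end{proof}

\subsection{The energy inequality}
In the last proof, $N$ appeared with the coefficient $J$, so that \eqref{null} could not be used. This is corrected by dividing the energy density by the Jacobian. Define
\[
\E[f]=\int_\A\frac{|Df|^2}{\det Df}\rmd z,\qquad U=\frac\eta J,\qquad V=\frac\xi J,\qquad \mathcal D=\|U_a\|^2+\|V_a\|^2+\|J_a\|^2 .
\]

\begin{proposition}\label{prop:energy}
For $0<t\leq t_0$,
\[
\E[f^t]+C^{-1}\int_0^t\!\!\int_I\chi\,\mathcal D\rmd c\rmd t'\leq\E[f]+\int_\A|\det Df-1|^2\rmd z+Ct .
\]
\end{proposition}

\begin{proof}
Changing variables, we find
\[
\E[f^t]=\int_I\Big(\frac{\lambda^2}{m}\oint J|U|^2+m\oint J|V|^2\Big)\rmd c .
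\]
We have $\partial_t(J|U|^2)=2U\cdot\eta_t-|U|^2J_t$, and likewise for $V$. Insert the equations of Lemma \ref{lem:evol} and integrate by parts in $a$. The terms $(\beta\,\cdot)_a$ cancel, the diffusion terms form a square, and $V\cdot\eta^\perp=-1$. The result is
\begin{align*}
\partial_t\oint J|U|^2&=-2\chi\oint\frac{J|U_a|^2}{q^2}+\chi'\oint\theta_a|U|^2,\\
\partial_t\oint J|V|^2&=-2\chi\oint\frac{J|V_a|^2}{q^2}-4\chi\oint N+\oint\Big((\chi'\theta_a-2\beta_aJ)|V|^2+2\chi'\frac{V\cdot\eta_a}{q^2}+2\beta_c\,V\cdot\eta\Big).
\end{align*}
Because $(\beta\lambda)_a=\chi'(\theta_a-1)$ and $\lambda_t=-\chi'$, equation \eqref{J} says that
\[
(J-\lambda)_t=\chi(J_a/q^2)_a+(\beta(J-\lambda))_a .
\]
Consequently,
\[
\partial_t\oint(J-\lambda)^2=-2\chi\oint\frac{J_a^2}{q^2}+\oint\beta_a(J-\lambda)^2 .
\]

We now estimate the terms without a sign. Since $\theta_c=(J\,\eta\times V_a-J_a)/q^2$,
\[
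|\theta_a|\leq C|U_a|,\qquad|\eta_a|\leq C(|U_a|+|J_a|),\qquad|\theta_c|\leq C(|V_a|+|J_a|).
\]
Lemma \ref{lem:crude} gives $\|V\|\leq C$, and therefore
\[
\big\||V|^2\big\|\leq\|V\|\sup_a|V|\leq C(1+\mathcal D^{1/4}).
\]
By \eqref{cutoff} and \eqref{beta}, all the unsigned terms other than $\oint N$ are thus bounded by
\begin{equation}\label{errors}
C\chi^{3/4}(1+\mathcal D^{3/4})+C\chi^{1/2}(1+\mathcal D^{1/2})\leq\varepsilon\chi\mathcal D+C_\varepsilon
\end{equation}
for every $\varepsilon>0$.

For the remaining term we integrate by parts across the loops, using \eqref{null}:
\[
-4\int_Im\chi\oint N\rmd c=2\int_I(m\chi)_c\oint\frac{\theta_a}{q^2}\rmd c\leq C\int_I\chi^{1/2}\mathcal D^{1/2}\rmd c .
\]
This is again of the form \eqref{errors}. The time derivatives of the weights $\lambda^2/m$ and $m$ contribute at most $C$, by Lemma \ref{lem:crude}. Choosing $\varepsilon$ small, we arrive at
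\[
\frac{\rmd}{\rmd t}\Big(\E[f^t]+\int_I\oint(J-\lambda)^2\rmd c\Big)\leq-C^{-1}\int_I\chi\mathcal D\rmd c+C .
\]
Integration in time proves the proposition.
\end{proof}

\section{Second derivatives of minimizers}\label{sec:second}

We return to non-smooth maps. We will use the following theorem of Daneri and Pratelli \cite{DP}. If $f$ is an orientation-preserving $L$-bi-Lipschitz embedding of a bounded planar open set, then there are smooth orientation-preserving embeddings $f_n$ of that set, with bi-Lipschitz constants bounded in terms of $L$, such that $f_n\to f$ uniformly and in $W^{1,2}$.

\begin{proposition}\label{prop:H2}
Let $f$ be a minimizer in a neighborhood of $\overline{B_6}$ that is $L$-bi-Lipschitz on $B_6$. Then
\[
\int_{B_{1/10}}|D^2f|^2\rmd z\leq C(L).
\]
\end{proposition}

\begin{proof}
We first work in $B_4$. Apply Section \ref{sec:relax} to the approximations $f_n$, marking the resulting objects with the index $n$. The Jacobians $\det Df_n$ are bounded above and below, and they converge to $1$ in $L^2$. In particular $\E[f_n]\to E[f;\A]$.

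\subsection*{Step 1}
Fix $t\in(0,t_0]$. By Lemmas \ref{lem:flow} and \ref{lem:crude}, the maps $f_n^t$ are bounded in $W^{1,2}(B_4)$, and $\det Df_n^t\to1$ in $L^1$. Let $\tilde f$ be the weak limit of any subsequence. Jacobians converge in the sense of distributions, so $\det D\tilde f=1$. Moreover, $\tilde f=f$ outside $\A$. Thus $\tilde f$ is an admissible competitor.

The function $(F,\delta)\mapsto|F|^2/\delta$ is convex for $\delta>0$. Lower semicontinuity and minimality therefore give
\[
\liminf_{n\to\infty}\E[f_n^t]\geq E[f;\A].
\]
By Proposition \ref{prop:energy},
\begin{equation}\label{dissip}
\limsup_{n\to\infty}\int_0^t\!\!\int_I\chi\,\mathcal D_n\rmd c\rmd t'\leq Ct .
\end{equation}

\subsection*{Step 2}
By \eqref{dissip}, there are $n_j\to\infty$ and $t_j\to0$ such that $\int_I\chi\,\mathcal D_{n_j}\rmd c\leq C$ at time $t_j$. Consider the maps $\f_{n_j}(\cdot,\cdot,t_j)$. By Lemma \ref{lem:crude}, they converge to $f(\sqrt{2c}\,e^{ia})$ weakly in $W^{1,2}$. By \eqref{Jdefect}, their Jacobians $J\sim1$ converge to $1$ in $L^1$. Hence $U\rightharpoonup f_a$ and $V\rightharpoonup f_c$ in $L^2$. The bound on $U_a$ and $V_a$ passes to the limit, and we obtain
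\[
\int_1^4\oint\big(|f_{aa}|^2+|f_{ca}|^2\big)\rmd c\leq C .
\]
Equivalently, the derivative of $Df$ along the rotation field $z^\perp$ is bounded in $L^2(\{\sqrt2<|z|<\sqrt8\})$.

\subsection*{Step 3}
Apply this conclusion to the discs of radius $4$ centered at $-2$ and at $-2i$. The two annuli so obtained contain $B_{1/10}$, where the rotation fields $(z+2)^\perp$ and $(z+2i)^\perp$ are uniformly transverse. Hence all first derivatives of $Df$ are bounded in $L^2(B_{1/10})$.
\end{proof}

\section{Regularity of minimizers: proof of Theorem \ref{thm:main} and Corollary \ref{cor:liouville}}\label{sec:reg}

\subsection{The inverse map as a pair of stream functions}
Let $f$ be a bi-Lipschitz minimizer of class $W^{2,2}$, and let $g=f^{-1}$ on a disc $D$ in its image. Then $g\in W^{2,2}(D)$. Given $\varphi\in C_c^\infty(D)$, let $\Phi_t$ be the flow of $\nabla^\perp\varphi$. The map $\Phi_t\circ f$ preserves area and has the same energy as its inverse $g\circ\Phi_{-t}$. Differentiating at $t=0$ gives
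\begin{equation}\label{weak}
\sum_{i=1}^2\int_D\Delta g_i\;\nabla^\perp\varphi\cdot\nabla g_i\rmd y=0 .
\end{equation}
Since $Dg$ is bounded, \eqref{weak} extends to all $\varphi\in W_0^{1,2}(D)$.

\begin{lemma}\label{lem:identity}
Let $g\in W^{2,2}(D;\R^2)$ satisfy $\det Dg=1$ and $|Dg|\leq L$. For $j=1,2$ there is $\theta_j\in W^{1,2}(D)$ such that $\nabla g_j=|\nabla g_j|e^{i\theta_j}$ and $|\nabla\theta_j|\leq L|D^2g|$. With $T_j=ie^{i\theta_j}$ and $u\in\{g_1,g_2\}$,
\begin{equation}\label{identity}
-\Delta u\;\nabla^\perp\theta_j\cdot\nabla u=|D^2u\,T_j|^2+\det D^2u .
\end{equation}
Moreover $|D^2u\,T_1|^2+|D^2u\,T_2|^2\geq C^{-1}|D^2u|^2$, where $C$ depends only on $L$.
\end{lemma}

\begin{proof}
We have $|\nabla g_j|\geq1/L$. A circle-valued $W^{1,2}$ map on a disc has a $W^{1,2}$ lifting \cite{BZ}. This yields $\theta_j$, with $\nabla\theta_j=D^2g_j\,T_j/|\nabla g_j|$.

The function $\nabla^\perp g_j\cdot\nabla u$ is constant. Differentiating it in the direction $T_j$ gives
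\[
|\nabla g_j|\,D^2u(T_j,T_j)+(D^2g_j\,T_j)^\perp\cdot\nabla u=0 ,
\]
that is, $\nabla^\perp\theta_j\cdot\nabla u=-D^2u(T_j,T_j)$. Every symmetric $2\times2$ matrix $H$ satisfies $(\operatorname{tr}H)H=H^2+(\det H)\,\mathrm{Id}$, and \eqref{identity} follows. The last assertion holds because $|T_1\times T_2|\geq L^{-2}$.
\end{proof}

\begin{lemma}\label{lem:hole}
Suppose in addition that $g$ satisfies \eqref{weak}. Then for concentric discs $B_r\subset B_{2r}\subset D$,
\[
\int_{B_r}|D^2g|^2\rmd y\leq C(L)\int_{B_{2r}\setminus B_r}|D^2g|^2\rmd y .
\]
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(B_{2r};[0,1])$ with $\zeta=1$ on $B_r$ and $|\nabla\zeta|\leq2/r$. A bar denotes the average over $B_{2r}\setminus B_r$. Test \eqref{weak} with $\varphi=\zeta(\theta_j-\overline{\theta_j})$, use \eqref{identity}, and sum over $j$. The determinants are handled by
\[
\int\zeta\det D^2u\rmd y=-\int\big(\partial_1u-\overline{\partial_1u}\big)\{\zeta,\partial_2u\}\rmd y .
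\]
We obtain
\[
\int_{B_r}|D^2g|^2\rmd y\leq\frac Cr\int_{B_{2r}\setminus B_r}|D^2g|\Big(|Dg-\overline{Dg}|+\sum_j|\theta_j-\overline{\theta_j}|\Big)\rmd y .
\]
The Cauchy--Schwarz and Poincar\'e inequalities on the annulus finish the proof.
\end{proof}

\subsection{Analyticity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A Lipschitz map with unit Jacobian is quasiregular. By the Sto\"ilow factorization \cite{AIM}, $f$ is therefore locally injective outside a discrete set. Let $f$ be injective near $z_*$. Then it is quasiconformal there, and so is its inverse $g$. As $Dg=(Df)^{-1}\circ g$ is bounded, $f$ is bi-Lipschitz near $z_*$.

The rescaling $f\mapsto r^{-1}f(z_*+r\,\cdot)$ preserves minimizers. Proposition \ref{prop:H2} thus shows that $f\in W^{2,2}$ near $z_*$. We now fill the hole in Lemma \ref{lem:hole}, following Widman \cite{Wid}:
\[
\int_{B_r}|D^2g|^2\rmd y\leq\frac{C}{C+1}\int_{B_{2r}}|D^2g|^2\rmd y .
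\]
Iteration gives $\int_{B_r}|D^2g|^2\lesssim r^{2\delta}$ for some $\delta\in(0,1)$, uniformly for centers near $f(z_*)$. By Morrey's lemma, $g$ and hence $f$ are of class $C^{1,\delta}$.

To conclude, we remove the constraint by means of a generating function, as in \cite{EG}. Rotate the target so that $\partial_1f_1(z_*)>0$, and write $y=f(z)$. Then $(y_1,z_2)$ are local coordinates, and the form $y_2\rmd y_1+z_1\rmd z_2$ is closed because $\det Df=1$. So there is a $C^{2,\delta}$ function $S(y_1,z_2)$ with
\[
y_2=S_1,\qquad z_1=S_2,\qquad S_{12}>0 .
\]
The chain rule gives $|Df|^2\rmd z=W(D^2S)\rmd y_1\rmd z_2$, where
\[
W(M)=\frac{|n(M)|^2}{M_{12}},\qquad n(M)=(1,M_{11},M_{22},\det M).
\]
Every small, smooth, compactly supported perturbation of $S$ generates an admissible competitor for $f$. Hence $S$ is a weak solution of the Euler--Lagrange equation of $\int W(D^2S)$.

Along a line $M+\varepsilon\,v\otimes v$ with $v\neq0$, both $n$ and $M_{12}$ are affine in $\varepsilon$. Therefore $W''=2M_{12}\,|(n/M_{12})'|^2$, and this is positive because $(n/M_{12})'=0$ would force $M_{12}'=M_{11}'=M_{22}'=0$. The Euler--Lagrange equation is thus a scalar elliptic equation of fourth order with analytic nonlinearity. Its $C^{2,\delta}$ weak solutions are smooth, by the Schauder estimates applied to difference quotients, and its smooth solutions are analytic \cite[Chapter 6]{Morrey}. So $S$ is analytic, and by the inverse function theorem so is $f$.
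\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
The map $f$ is a quasiconformal embedding of the plane, so it is onto \cite{AIM}. Its inverse $g$ has bounded gradient, and $f$ is globally bi-Lipschitz. The integral $\int|D^2f|^2$ is invariant under rescaling, so Proposition \ref{prop:H2} gives $D^2f\in L^2(\R^2)$. Hence $D^2g\in L^2(\R^2)$. Letting $r\to\infty$ in Lemma \ref{lem:hole}, we find $D^2g=0$.
\end{proof}

\section{Rigidity of periodic equilibria: proof of Theorem \ref{thm:periodic}}\label{sec:periodic}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Write $f(z)=Pz+v(z)$, with $P$ a matrix and $v$ periodic. Averaging the Jacobian over a period cell gives $\det P=1$. Thus $f$ is a proper local diffeomorphism of the plane, and so a diffeomorphism. Its inverse $g$ is $C^2$, and $Dg$ is periodic with respect to the image of the lattice under $P$. Let $\mathbb T$ be the corresponding torus.

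Equation \eqref{equil} reads $\Delta f=\nabla(p\circ g)\circ f$. Hence the energy is stationary under the variations $\Phi_t\circ f$ of Section \ref{sec:reg}, and \eqref{weak} holds on every disc. By a partition of unity, it holds on $\mathbb T$ for every periodic $\varphi\in C^1$.

The angle $\theta_j$ is the sum of a periodic $C^1$ function and a linear function $k\cdot y$. The linear part makes no contribution, because $\int_{\mathbb T}\Delta u\;k^\perp\cdot\nabla u=0$ whenever $\nabla u$ is periodic. We may therefore take $\varphi=\theta_j$ in \eqref{weak}. Since also $\int_{\mathbb T}\det D^2g_i=0$, the identity \eqref{identity} gives
\[
\sum_{i,j}\int_{\mathbb T}|D^2g_i\,T_j|^2\rmd y=0 .
\]
By the last assertion of Lemma \ref{lem:identity}, $g$ is affine, and so is $f$.
\end{proof}

We close with two comments on the hypotheses of Theorem \ref{thm:main}.

\begin{remark}[Branch points]
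The double covering $f(z)=z^2/(\sqrt2\,|z|)$ is Lipschitz, preserves area, and solves \eqref{equil} away from the origin, where it is not $C^1$; see \cite{Bevan}. The images of circles around the origin are not embedded, so they do not form a laminar family. We do not decide whether minimizers can have such points.
\end{remark}

\begin{remark}[Minimality]
Minimality, as opposed to stationarity, is needed only in Proposition \ref{prop:H2}, where $f$ is compared with maps whose gradients need not be uniformly close to $Df$. Our argument does not decide whether every bi-Lipschitz weak solution of \eqref{equil} is smooth.
\end{remark}

\end{document}
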